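# The rationality problem for $\mathbf{PGL}_r$-bundles

Claude

*Autonomous unpublished manuscript*

## Introduction

The moduli space of semi-stable principal bundles on a curve $X$, for a semi-simple group, has unirational components, and it is natural to ask whether they are rational. Let $M_r^d$ be the moduli space of semi-stable vector bundles of rank $r$ with fixed determinant of degree $d$. It is rational when $r$ and $d$ are coprime [K-S]. For the projective group the components are the quotients $M^d_{\mathbf{PGL}_r}=M_r^d/J_r$, where $J_r$ is the $r$-torsion of the Jacobian. Their rationality was investigated in [B-H-H], where the Artin–Mumford obstruction is shown to vanish. We know of no case of genus $\ge 3$ which is decided in the literature. We will prove:

**Theorem.** *Let $X$ be a very general complex curve of genus $g\ge 3$. For every $r\ge 2$ and every $d$, the variety $M^d_{\mathbf{PGL}_r}$ is not retract rational, hence not stably rational. The degree of any unirational parametrization of it is divisible by every prime factor of $r$.*

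The bound on the genus is the best one valid for all $r$, since both components of $M_{\mathbf{PGL}_2}$ are rational in genus $2$. The proof uses no degeneration. It needs only an explicit condition on the Hodge group of the Prym varieties of $X$, so it also applies to some curves over number fields (§5).

We study a class $B$ of degree $3$ coming from the cohomology of $J_r$. Its ramification is carried by the fixed loci of $J_r$, which are governed by Prym varieties [N-R2]. If the moduli space were retract rational, the Bockstein of $B$ would be the second Chern class of an element of equivariant K-theory, on which we could act by an element of the Hodge group of a single Prym variety (§§2 and 3). This would produce a class concentrated on one fixed locus. The Lefschetz formula forces such a class to be highly divisible, and ours is not (§4).

The Lefschetz formula was applied to these fixed loci in [N-R2] and [B]. The passage through zero-cycles follows [Me], [V] and [CT-P]. The idea of testing coniveau or algebraicity by topological operations, alone or together with Hodge theory, appears in [B-O], [Be] and [H].

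## 1. Prym varieties

**(1.1)** Let $X$ be a smooth projective complex curve of genus $g\ge3$, with a base point $x$. We view an element of $J_m$ as a flat line bundle trivialized at $x$, that is, as a homomorphism $H_1(X,\mathbf Z)\to\mu_m$. We identify $\mu_m$ with $\mathbf Z/m$ by means of $e^{2\pi i/m}$. The bundles in $M_r^d$ have determinant $\mathcal O_X(dx)$.

We fix a prime $p$ dividing $r$, and let $q$ be the largest power of $p$ dividing $r$. We put $G=J_q$ and $\zeta=e^{2\pi i/q}$.

**(1.2)** Let $m$ divide $q$, and let $\gamma\in J_m$. Let $\pi:X'\to X$ be the associated $\mathbf Z/m$-covering, and $\sigma$ a generator of its group. The curve $X'$ is disconnected if $\gamma$ has order $<m$.

Let $P$ be the variety of line bundles on $X'$ with a given norm and with multidegree in a given $\sigma$-orbit. The group $J_m/\langle\gamma\rangle$ acts freely on $P$ by $\xi\mapsto\xi\otimes\pi^*\eta$, and we denote the quotient by $A$. This action commutes with $\sigma$. We put $\Delta=J_m/\langle\gamma\rangle\times\langle\sigma\rangle$.

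Fix an area form on $X$, and give each $\xi\in P$ its unitary connection of constant curvature. The holonomy along a $1$-cycle $e$ of $X'$ is a map $h_e:P\to U(1)$. It satisfies
$$h_e(\sigma^*\xi)=h_{\sigma e}(\xi),\qquad h_e(\xi\otimes\pi^*\eta)=\eta(\pi_*e)\,h_e(\xi),\qquad \prod_i h_{\sigma^ie}=\text{constant}.$$
Its class $[e]\in H^1(P,\mathbf Z)$ will be viewed in $H^1(A,\mathbf Q)$. It is integral on $A$ when $\pi_*e$ is divisible by $m$. We have $\sum_i[\sigma^ie]=0$, and $e\mapsto[e]$ is a morphism of Hodge structures up to a Tate twist. Let $u_e:\Delta\to\mathbf Z/m$ be the evaluation on $\pi_*e$, extended by $u_e(\sigma)=0$.

**Lemma 1.3.** *For $e,e'\in H_1(X',\mathbf Z)$ there is a class $z\in H^2_\Delta(P,\mathbf Z)$ which reduces to $-u_eu_{e'}$ modulo $m$, and whose image in $H^2(A,\mathbf Q)$ is*
$$z_A=m\sum_i[\sigma^ie]\wedge[\sigma^ie'].$$

*Proof*: Let $T=\{t\in U(1)^m\mid\prod t_i=1\}$. After multiplication by a constant, $(h_{\sigma^ie})_i$ maps $P$ to $T$. This map is equivariant, with $J_m$ acting on $T$ by scalars through $u_e$, and $\sigma$ by cyclic permutation.

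The homotopy quotient of $T$ by $\mu_m\times\langle\sigma\rangle$ has fundamental group $R\rtimes\langle\sigma\rangle$, where $R=\mathbf Z^m/\mathbf Z(1,\dots,1)$. The projection onto $R$ is a cocycle, and gives a class $\tilde u_e\in H^1_\Delta(P,R)$. The sum of coordinates $R\to\mathbf Z/m$ takes $\tilde u_e$ to $\pm u_e$, with a sign independent of $e$.

The form $b(a,a')=m\sum a_ia'_i-\sum a_i\sum a'_i$ is well defined and $\sigma$-invariant on $R$. We take $z=b(\tilde u_e\cup\tilde u_{e'})$. ∎

**(1.4)** Choose a standard basis $a_1,b_1,\dots,a_g,b_g$ of $H_1(X,\mathbf Z)$. Let $\alpha\in G$ take the value $\zeta$ on $b_g$ and the value $1$ on the other basis elements. Let $X_\alpha$ be the corresponding covering, of degree $q$.

Let $e_1,\dots,e_{2g-2}$ be lifts of $a_1,b_1,\dots,a_{g-1},b_{g-1}$ to one sheet of $X_\alpha$. A basis of $H_1(X_\alpha,\mathbf Z)$ consists of the $\sigma^ie_j$ and two invariant classes, lying over $a_g$ and $qb_g$. For this covering, holonomy gives identifications
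$$P\cong\mu_q\times T^{2g-2},\qquad A\cong(T/\mu_q)^{2g-2}.$$
In particular $H^1(A,\mathbf Z)$ is spanned by the classes $[(\sigma-1)\sigma^ie_j]$. The classes
$$v_{jk}=\sum_i\zeta^{ki}[\sigma^ie_j]\qquad(1\le j\le 2g-2,\ \ 1\le k\le q-1)$$
form a basis of $H^1(A,\mathbf C)$. Since the square of $\det(\zeta^{ki})_{0\le k,i<q}$ is $\pm q^q$, we have
$$\int_P\ \prod_{j,k}v_{jk}=\pm\, q^{q(g-1)+1}.\tag{1.4 a}$$

**(1.5)** For a cyclic subgroup $C\subset G$, let $X_C$ be the associated connected covering. Put $V_0=\bigoplus_C H_1(X_C,\mathbf Q)$.

We define an endomorphism $\nu$ of $V_0$, of square zero. It vanishes on the summands with $C\neq\langle\alpha\rangle$. On $H_1(X_\alpha,\mathbf Q)$ it is given by
$$\nu(\sigma^ie_1)=(\sigma^{q/p}-1)(\sigma^{-q/p}-1)\,\sigma^ie_2,$$
and by zero on the other basis elements. Write $\operatorname{Hg}$ for the Hodge group, that is, the special Mumford–Tate group. Our hypothesis on $X$ is:

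> **(H)** The endomorphism $\nu$ belongs to the Lie algebra of $\operatorname{Hg}(V_0)$.

**Proposition 1.6.** *A very general curve of genus $g\ge3$ satisfies* (H).

*Proof*: Let $\widehat X$ be the maximal abelian covering of $X$ of exponent $q$. Let $S$ be the derived group of the centralizer of $\operatorname{Gal}(\widehat X/X)$ in $\operatorname{Sp}(H_1(\widehat X))$. For $g\geq 3$, the Zariski closure of the monodromy of the family of these coverings contains $S$ [Lo]. At a very general point, a subgroup of finite index of the monodromy lies in the Mumford–Tate group ([De], 7.5). Hence $S$ lies in the Hodge group.

Now $H_1(X_C,\mathbf C)$ is the sum of the isotypic components of $H_1(\widehat X,\mathbf C)$ for the characters in $C$. On $H_1(X_\alpha,\mathbf C)$, the operator $\nu$ vanishes on the components of order $<q$. Extend it by zero to the remaining components of $H_1(\widehat X,\mathbf C)$. The result is nilpotent, infinitesimally symplectic, and commutes with the Galois group, so it lies in $\operatorname{Lie}S$. It induces $\nu$ on $V_0$. ∎

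**(1.7)** *We assume* (H) *until the end of §4.* Let $V$ be a polarizable rational Hodge structure. The map $\operatorname{Hg}(V\oplus V_0)\to\operatorname{Hg}(V_0)$ is a surjection of reductive groups. So the nilpotent element $\nu$ has a unique lift to the sum of those simple factors of the Lie algebra which are not killed. These lifts are compatible as $V$ varies.

Their exponentials define an automorphism $\varphi$ of the rational cohomology of *every* smooth projective variety. It respects cup-products, commutes with morphisms of Hodge structures (Tate twists allowed), and fixes algebraic classes.

**Lemma 1.8.** *In Lemma 1.3, we have $(\varphi-1)z_A=0$ unless $\langle\gamma\rangle=\langle\alpha\rangle$. In that case $m=q$, and $(\varphi-1)z_A=q\sum_i\sigma^i\omega$ for some $\omega\in H^2(A,\mathbf Z)$.*

*Proof*: If $\langle\gamma\rangle\ne\langle\alpha\rangle$, then $\varphi$ is trivial on $H_1(X')$. Otherwise, with $\operatorname{Tr}=\sum\sigma^i$,
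$$(\varphi-1)z_A=q\operatorname{Tr}\big([\nu e]\wedge[\varphi e']+[e]\wedge[\nu e']\big).$$
The image of $H_1(X_\alpha,\mathbf Z)$ under $\nu$ lies in $(\sigma-1)^2H_1(X_\alpha,\mathbf Z)$. Moreover
$$\operatorname{Tr}\big([(\sigma-1)^2c]\wedge[c']\big)=\operatorname{Tr}\big([(\sigma-1)c]\wedge[(\sigma^{-1}-1)c']\big),$$
and both factors on the right are integral on $A$. ∎

Here is the precise form of our result.

**Theorem 1.9.** *Assume* (H), *and let $Y$ be a smooth projective model of $M^d_{\mathbf{PGL}_r}$. There are a field $F\supset\mathbf C$ and a class of degree zero in $CH_0(Y_F)$ which is not killed by any integer prime to $p$.*

The degree zero part of $CH_0(Y_F)$ is a birational invariant. It vanishes if $Y$ is retract rational ([CT-P], §1), and it is killed by the degree of any unirational parametrization. So Theorem 1.9 and Proposition 1.6 imply the theorem of the introduction.

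## 2. Zero-cycles on $M_{\mathbf{PGL}_r}$

**(2.1)** Let $k$ be a finitely generated field over $\mathbf C$. We write $H^i(k,\mathbf Z)$ for the direct limit of the Betti cohomology groups of the smooth models of $k$. With finite coefficients this limit is Galois cohomology. We use residues and corestrictions as in Bloch–Ogus theory (see [CT-V]). A function $f\in k^*$ has a class $(f)\in H^1(k,\mathbf Z)$.

Let $Z$ be a smooth projective model of $k$. A class $w\in H^2(k,\mathbf Z)$ extends to $Z$ if and only if its residues vanish. These residues lie in torsion-free groups, so *$w$ extends as soon as a nonzero multiple of $w$ does*. Two extensions differ by a divisor class, which is fixed by $\varphi$.

We call $w$ *admissible* if it has an extension $\bar w\in H^2(Z,\mathbf Z)$ such that
$$(\varphi-1)\bar w\in q\,H^2(Z,\mathbf Z)\quad\text{in }H^2(Z,\mathbf Q).$$
The condition on $\bar w$ is preserved by pull-back, and by push-forward under generically finite morphisms. Thus the admissible classes form a subgroup, independent of $Z$ and stable under corestriction.

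We call a class in $H^3(F,\mathbf Z)$ *special* if it is a sum of classes $\operatorname{cor}_{k/F}((f)\cup w)$, with $k/F$ finite and $w$ admissible.

**Lemma 2.2.** *The residue of a special class along a prime divisor $D$ of a smooth model of $F$ is admissible.*

*Proof*: The residue of $\operatorname{cor}_{k/F}((f)\cup w)$ is $\sum_i\operatorname{ord}_{D_i}(f)\operatorname{cor}(\bar w|_{D_i})$, where the $D_i$ are the divisors above $D$ on a suitable model of $k$. ∎

**(2.3)** Let $u_0,u_1,u_2:G\to\mathbf Z/q$ be the evaluations on $b_g,a_1,a_2$. We put
$$B=u_0u_1u_2\in H^3(G,\mathbf Z/q).$$
Let $U$ be the quotient by $J_r$ of the locus of stable bundles in $M_r^d$ with trivial stabilizer. It is smooth, and we choose $Y$ to contain it. A point $y\in U(k)$ gives a homomorphism $\rho:\operatorname{Gal}(k)\to J_r$. Let $\rho_p:\operatorname{Gal}(k)\to G$ be its $p$-primary part, and put $B(y)=\rho_p^*B$.

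**Proposition 2.4.** *Let $k$ be finitely generated over $\mathbf C$, and let $y\in U(k((t)))$. The residue of $B(y)$ in $H^2(k,\mathbf Z/q)$ is the reduction of an admissible class.*

*Proof*: Put $K=k((t))$, so that $\operatorname{Gal}(K)=\widehat{\mathbf Z}\times\operatorname{Gal}(k)$. Let $\iota$ be the element $1$ of the factor $\mathbf Z_p\subset\widehat{\mathbf Z}$, and put $\gamma=\rho(\iota)\in G$.

*a) A limit bundle.* Lift $y$ to a stable bundle $E$ on $X_{\bar K}$. For $s\in\operatorname{Gal}(K)$, consider the isomorphisms $s^*E\to E\otimes\rho(s)$ which respect the determinants. They form a central extension $\mathcal G$ of $\operatorname{Gal}(K)$ by $\mu_r$.

Extend $E$ to $X\times\operatorname{Spec}k'[[t^{1/n}]]$, for some $n$ and some finite extension $k'/k$. Tensoring by a constant line bundle identifies the extensions of $E$ with those of $E\otimes\rho(s)$, so $\mathcal G$ acts on the set of extensions. Ours has a finite orbit.

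Enlarge $k'$ and $n$, and take the reflexive hull of the sum of its transforms. This is an invariant extension. It is locally free, because the surface is regular. Its special fibre is a bundle $E_0$ on $X_{\bar k}$ with determinant $\mathcal O(dx)$, on which $\mathcal G$ still acts. We do not need $E_0$ to be semi-stable.

*b) A point of a Prym variety.* A lift $\psi\in\mathcal G$ of $\iota$ gives a linear isomorphism $E_0\to E_0\otimes\gamma$, some power of which is the identity. Since $\iota\in\mathbf Z_p$, the commutators of $\psi$ with $\mathcal G$ lie in $\mu_q$. Let $\mu_m\subset\mu_q$ be generated by these commutators and by the values of $\gamma$. Let $\pi:X'\to X$ be the $\mathbf Z/m$-covering attached to $\gamma$.

On $\pi^*E_0$, the map $\psi$ becomes an automorphism of finite order, which $\sigma$ multiplies by a generator of $\mu_m$. Choose a set of representatives of $\mathbf C^*/\mu_m$, and let $E'$ be the sum of the eigenbundles whose eigenvalues lie in this set. Then $E_0=\pi_*E'$. On each component of $X'$ the multiplicities of the eigenvalues are invariant under $\mu_m$, by the definition of $m$. So $E'$ has constant rank $r/m$.

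The commutators with $\psi$ define a homomorphism $\tau:\operatorname{Gal}(k)\to\mathbf Z/m$ such that $s^*E'\cong(\sigma^{\tau(s)})^*E'\otimes\pi^*\rho(s)$. Hence $\xi=\det E'$ satisfies
$$s^*\xi\cong(\sigma^{\tau(s)})^*\xi\otimes\pi^*\rho(s)^{r/m},\qquad \operatorname{Nm}\xi=\mathcal O(dx)\otimes(\det\pi_*\mathcal O_{X'})^{-r/m}.$$
In other words, the $\Delta$-torsor over $k$ defined by $(\rho^{r/m},\tau)$ has an equivariant map to a variety $P$ as in (1.2).

*c) The residue.* Squares of degree one classes vanish in the cohomology of a field containing $\mathbf C$. So we may view $B$ in $\Lambda^3\operatorname{Hom}(G,\mathbf Z/q)$. Up to sign, the residue of $B(y)$ is then the pull-back to $\operatorname{Gal}(k)$ of the contraction $i_\gamma B$.

Write $\gamma$ as a power of an element of order $q$, and complete that element to a basis of $G$. This shows that $i_\gamma B$ is a sum of terms $\frac qm\,u\wedge u'$, where $u,u'$ are evaluations on homology classes killed by $\gamma$. Such classes are of the form $\pi_*e$ and $\pi_*e'$.

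Pull back the class $z$ of Lemma 1.3 through the torsor of *b)*. We get $z(y)\in H^2(k,\mathbf Z)$, which reduces modulo $m$ to $-(r/q)^2\rho_p^*(uu')$. Since $r/q$ is prime to $p$, it remains to prove that $\frac qm z(y)$ is admissible.

*d) Admissibility.* Let $f:Z'\to Z$ be a smooth projective equivariant model of the $\mathbf Z/m$-torsor $\tau$, with its equivariant morphism $h:Z'\to A$. The class $m\,z(y)$ is the restriction of $f_*h^*z_A$. So $z(y)$ has an extension $\bar z$ to $Z$, and
$$(\varphi-1)\bar z=\tfrac1m\,f_*h^*(\varphi-1)z_A.$$
Since $f_*h^*\sigma^i=f_*h^*$, Lemma 1.8 shows that this is either $0$ or $q\,f_*h^*\omega$. ∎

**Proposition 2.5.** *Let $F$ be finitely generated over $\mathbf C$, let $y\in U(F)$ and $y_0\in U(\mathbf C)$. Suppose that $n(y-y_0)=0$ in $CH_0(Y_F)$, with $n$ prime to $p$. Then $B(y)$ is the reduction of a special class.*

*Proof*: We use the moving lemma for the cycle complex of a smooth projective variety ([Le], Part I, Ch. II, 3.5): the cycles in good position with respect to a given closed subset form a quasi-isomorphic subcomplex. Applied to $Y\smallsetminus U$, it gives
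$$n(y-y_0)=\sum_i h_{i*}\operatorname{div}(f_i).$$
Here $h_i:C_i\to Y_F$ is a morphism from a smooth projective curve whose image meets $U$, and $\operatorname{div}(f_i)$ is supported in $h_i^{-1}(U)$.

Apply Weil reciprocity to the class $(f_i)\cup h_i^*B$. A point $c$ of $h_i^{-1}(U)$ contributes $\operatorname{ord}_c(f_i)\operatorname{cor}B(h_i(c))$. Any other point contributes $\pm\operatorname{cor}\big((f_i(c))\cup\partial_c h_i^*B\big)$, which is the reduction of a special class by Proposition 2.4. Sum over $i$. Since $B(y_0)=0$, the class $nB(y)$ is the reduction of a special class, and $n$ is invertible modulo $q$. ∎

## 3. The action of $J_q$ on parabolic bundles

**(3.1)** We will test $B$ on a smooth projective variety. Write $d=d'\frac rq+d''q$. Let $N$ be the moduli space of pairs $(E,\ell)$, where

- $E$ is semi-stable of rank $q$, with determinant $\mathcal O(d'x)$;
- $\ell\subset E_x$ is a line which lies in no proper subbundle of the same slope as $E$.

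These are the stable parabolic bundles for a small weight on $\ell$, and for this weight semi-stability implies stability. So $N$ is a smooth projective fine moduli space ([M-S], [B-Y]). The group $G$ acts on it by tensor product. The following is the parabolic form of the description of fixed points in [N-R2].

**Proposition 3.2.** *a) For $\gamma\ne1$, the fixed locus $N^\gamma$ has codimension $\ge2$.*

*b) If $\gamma$ does not generate $\langle\alpha\rangle$, then $\varphi$ acts trivially on $H^*(N^\gamma,\mathbf Q)$.*

*c) If $\gamma$ generates $\langle\alpha\rangle$, then $N^\gamma$ is a variety $P$ as in* (1.4). *Each nontrivial $q$-th root of unity is an eigenvalue of $\gamma$ on the normal bundle, with multiplicity $q(g-1)+1$.*

*Proof*: Let $\gamma$ have order $m$, and let $\pi:X_\gamma\to X$ be the connected covering, with base point $\tilde x$ above $x$. If $(E,\ell)$ is fixed by $\gamma$, there is a unique isomorphism $E\to E\otimes\gamma$ which is the identity on $\ell$. Its $m$-th power is $1$. So $E=\pi_*E'$, with $E'$ of rank $q/m$ and $\ell\subset E'_{\tilde x}$. By the uniqueness of the Harder–Narasimhan filtration, $(E,\ell)$ is stable if and only if $(E',\ell)$ is.

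Thus $N^\gamma$ is the space of stable pairs $(E',\ell)$ on $X_\gamma$ for which $\operatorname{Nm}\det E'$ is a given line bundle. Its dimension is $(q^2/m-1)(g-1)+q/m-1$, which gives *a)*.

Each component of $N^\gamma$ is dominated by the product of a Prym variety of $X_\gamma$ and a space of stable pairs on $X_\gamma$ with fixed determinant. The rational cohomology of the latter is generated by the Künneth components of the universal Chern classes [B-R]. So $\varphi$ is trivial on $H^*(N^\gamma,\mathbf Q)$ if it is trivial on $H^1(X_\gamma,\mathbf Q)$. This gives *b)*.

In case *c)*, $E'$ is a line bundle $\xi$. The eigenbundles of $\gamma$ in $\mathcal{E}nd\,E$ are the bundles $\pi_*(\xi^{-1}\otimes\sigma^{k*}\xi)$, each of Euler characteristic $-q(g-1)$. Each nontrivial eigenvalue also occurs once in $\operatorname{Hom}(\ell,E_x/\ell)$. The tangent space is $H^1$ of the sheaf of trace-free endomorphisms preserving $\ell$, and $H^0$ of this sheaf vanishes. The multiplicities follow. ∎

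**(3.3)** There is a bundle $V$ of rank $r/q$ and determinant $\mathcal O(d''x)$ such that, for general $E\in M_q^{d'}$, the bundle $E\otimes V$ is stable with trivial stabilizer in $J_r$.

Indeed these conditions are open. By the Narasimhan–Seshadri theorem, they hold when the projective unitary representations of $E$ and $V$ have jointly dense image in $PU(q)\times PU(r/q)$. To obtain such representations, choose topological generators on the first handle and solve the commutator relation on the second.

We get a $G$-equivariant rational map $N\dashrightarrow M_r^d$, namely $(E,\ell)\mapsto E\otimes V$. It defines a point $y\in U(F)$, where $F=\mathbf C(N)^G$. The class $B(y)$ is the restriction to $F$ of the image of $B$ in $H^3_G(N,\mathbf Z/q)$, which we still denote by $B$. Let $\beta B\in H^4_G(N,\mathbf Z)$ be its Bockstein.

**(3.4)** Let $K^*_G$ denote equivariant *topological* K-theory. For $s\in K^*_G(N)$ and $\gamma\in G$, decompose $s|_{N^\gamma}=\sum s_\lambda$ according to the eigenvalues of $\gamma$, and put
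$$\operatorname{ch}_\gamma(s)=\sum\lambda\operatorname{ch}(s_\lambda)\in H^*(N^\gamma,\mathbf C).$$

**Proposition 3.5.** *Suppose that $B(y)$ is the reduction of a special class. Then there are $s,s'\in K^0_G(N)$ such that $c_1(s)=0$ and $c_2(s)=-\beta B$ in $H_G^*(N,\mathbf Z)$, and*
$$\operatorname{ch}_\gamma(s')=\varphi\operatorname{ch}_\gamma(s)\quad\text{for all }\gamma\in G.$$

*Proof*: Let $\widetilde B$ be the special class. By Proposition 3.2 *a)*, we can find an open subset $W\subset N/G$ with complement of codimension $\ge2$, over which $G$ acts freely, and a smooth divisor $D\subset W$, such that $\widetilde B$ is defined on $W\smallsetminus D$ and lifts $B$ there.

Lift $B$ to an integral cochain $b$ on $W$, and write $db=qc$. On $W\smallsetminus D$ we can write $b=\tilde b+qe$, where $\tilde b$ is a cocycle representing $\widetilde B$. The pair $(c,e)$ defines a class
$$w\in H^4(W,W\smallsetminus D;\mathbf Z)=H^2(D,\mathbf Z).$$
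Its Gysin image is $\beta B$, and $qw$ is the residue of $\widetilde B$, up to sign.

Let $\bar D$ be a smooth projective compactification of $D$. By Lemma 2.2, the class $qw$ is admissible on each component. By (2.1), after shrinking $W$ in codimension $2$, the class $w$ extends to $\bar w\in H^2(\bar D,\mathbf Z)$. Admissibility of $qw$ says that $\varphi\bar w$ *is the image of an integral class* $\bar w'$.

Let $Z$ be a smooth projective $G$-equivariant compactification of the inverse image of $D$ in $N$. Choose it with an equivariant morphism $j:Z\to N$ and an invariant morphism $h:Z\to\bar D$. Let $L,L'$ be topological line bundles on $\bar D$ with Chern classes $\bar w,\bar w'$. Put
$$s=j_!(h^*L-1),\qquad s'=j_!(h^*L'-1).$$
By the equivariant Riemann–Roch theorem, $\operatorname{ch}_\gamma(s)$ is obtained from $e^{\bar w}-1$ by pull-back, multiplication by complex combinations of algebraic classes, and push-forward. These operations commute with $\varphi$. Hence $\operatorname{ch}_\gamma(s')=\varphi\operatorname{ch}_\gamma(s)$.

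On Borel constructions, $h^*L-1$ has skeletal filtration $2$, with leading term $h^*\bar w$. The map $j_!$ raises the filtration by $2$ and acts as $j_*$ on leading terms, since both come from the Gysin map of connective K-theory. Therefore $c_1(s)=0$ and $c_2(s)=-j_*h^*\bar w$.

Finally, $\beta B-j_*h^*\bar w$ vanishes outside a subset of codimension $2$. So it is the class of an invariant cycle $\sum n_iS_i$, with each $S_i$ reduced, invariant and of codimension $2$. We add $\sum n_i[\mathcal O_{S_i}]$ to both $s$ and $s'$. This gives $c_2(s)=-\beta B$, and preserves the other properties because $\varphi$ fixes algebraic classes. ∎

## 4. The Lefschetz formula

In this section $P=N^\alpha$, and $A$ and the $v_{jk}$ are as in (1.4). If $\gamma$ generates $\langle\alpha\rangle$, the classes $\operatorname{ch}_\gamma(s)$ are $G$-invariant, and we view them on $A$.

**Lemma 4.1.** *Let $\gamma$ generate $\langle\alpha\rangle$. For each $(j,k)$ there is a class $\tau_{jk}\in K^1_G(N)$ with $\operatorname{ch}_\gamma(\tau_{jk})=(\zeta^{-k}-1)\,v_{jk}$.*

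*Proof*: Normalize the universal bundle $\mathcal E$ on $X\times N$ by trivializing the universal line $\ell$. For $\eta\in G$ there is then a unique isomorphism $(1\times\eta)^*\mathcal E\cong\mathcal E\otimes\eta$ which respects the trivializations. All the $\eta$ are trivialized on the pointed covering $\widehat X$. So the pull-back $\widehat{\mathcal E}$ of $\mathcal E$ to $\widehat X\times N$ is $G$-equivariant, with $G$ acting trivially on $\widehat X$.

Represent $c=(\sigma-1)e_j$ by a loop in $X_\alpha$. Its image in $H_1(X,\mathbf Z)$ is zero, so it lifts to a loop in $\widehat X$. The restriction of $\Lambda^n\widehat{\mathcal E}$ to $S^1\times N$ has a component in $K^1_G(N)$.

Over $X_\alpha\times P$, the bundle $\mathcal E$ becomes $\bigoplus_i\sigma^{i*}\mathcal P$, where $\mathcal P$ is the Poincaré bundle normalized at $\tilde x$. The element $\gamma$ acts on the $i$-th summand by $\omega^i$, for some primitive $q$-th root of unity $\omega$. On $S^1\times P$, this summand has Chern character $1\pm dt\wedge[\sigma^ic]$.

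The elementary symmetric function of degree $n-1$ in the $\omega^l$ $(l\neq i)$ is $(-\omega^i)^{n-1}$. So our class has $\operatorname{ch}_\gamma$ equal to $\pm\sum_i\omega^{ni}[\sigma^ic]$. Choosing $n$ with $\omega^n=\zeta^k$ gives the lemma. ∎

**Proposition 4.2.** *Let $\kappa\in K^0_G(N)$. Assume that $\operatorname{ch}_\gamma(\kappa)$ vanishes when $\gamma$ does not generate $\langle\alpha\rangle$, and has no term of degree $0$ when it does. Then for every generator $\gamma$ of $\langle\alpha\rangle$, the coefficients of the degree $2$ part of $\operatorname{ch}_\gamma(\kappa)$ in the basis $v_{jk}\wedge v_{j'k'}$ lie in $q(1-\zeta)^3\,\mathbf Z[\zeta]$.*

*Proof*: Let $c$ be the coefficient of $v_{jk}\wedge v_{j'k'}$. Let $\tau\in K^0_G(N)$ be the product of all the classes of Lemma 4.1, except $\tau_{jk}$ and $\tau_{j'k'}$. The index of $\kappa\tau$ is a virtual character $\Phi$ of $G$. By the Lefschetz formula [A-S],
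$$\Phi(\eta)=\int_{N^\eta}\frac{\operatorname{ch}_\eta(\kappa\tau)\operatorname{Todd}(N^\eta)}{\operatorname{ch}_\eta(\lambda_{-1}\mathcal N_\eta^*)},$$
where $\mathcal N_\eta$ is the normal bundle of $N^\eta$.

Thus $\Phi$ vanishes outside $\langle\alpha\rangle$, and the multiplicity of a character of $G$ in $\Phi$ depends only on its restriction to $\langle\alpha\rangle$. So the restriction of $\Phi$ to $\langle\alpha\rangle$ is $q^{2g-1}$ times a virtual character. Since moreover $\Phi(1)=0$, we get
$$\Phi(\gamma)\in q^{2g-1}(1-\zeta)\,\mathbf Z[\zeta].$$

On the other hand, $\operatorname{ch}_\gamma(\kappa\tau)$ has top degree on $P$, so only the constant term of the denominator matters. This term is $q^{q(g-1)+1}$ by Proposition 3.2 *c)*. Using (1.4 a) and $\prod_{k=1}^{q-1}(1-\zeta^k)=q$, we find
$$\Phi(\gamma)=\pm\frac{c\;q^{2g-2}}{(\zeta^{-k}-1)(\zeta^{-k'}-1)}.$$
Each factor of the denominator is divisible by $1-\zeta$, whence the result. ∎

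**(4.3)** *Proof of Theorem 1.9*: Let $y\in U(F)$ be the point of (3.3), and let $y_0\in U(\mathbf C)$. Suppose that $y-y_0$ is killed by an integer prime to $p$. Propositions 2.5 and 3.5 give classes $s$ and $s'$. By Proposition 3.2 *b)*, the class $\kappa=s'-s$ satisfies the hypotheses of Proposition 4.2.

*a) Restriction to $P$.* Write $G=\langle\alpha\rangle\times G_0$ with $G_0=\operatorname{Ker}u_0$, so that $A=P/G_0$. Let $\chi$ be the character of $\langle\alpha\rangle$ with $\chi(\alpha)=\zeta$. Then
$$s|_P=\sum_{i=0}^{q-1}\chi^is_i,\qquad s_i\in K^0(A).$$
Put $n_i=c_1(s_i)$. The condition $c_1(s)=0$ gives $\sum n_i=0$. The Whitney formula then shows that the component of $c_2(s)$ in $H^2(A,\mathbf Z)\otimes H^2(\langle\alpha\rangle,\mathbf Z)$ is $-\big(\sum i\,n_i\big)\otimes c_1(\chi)$.

By (1.2), the classes $u_1,u_2\in H^1(A,\mathbf Z/q)$ are, up to sign, the reductions of the integral classes $[qe_1]$ and $[qe_3]$. Also $\beta u_0=\pm c_1(\chi)$. So the equality $c_2(s)=-\beta B$ gives
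$$\sum i\,n_i\equiv\pm\,[qe_1]\wedge[qe_3]\pmod{q\,H^2(A,\mathbf Z)}.\tag{4.3 a}$$

*b) Two linear forms.* Let $\mu_j$ be the coordinate along $v_{j1}$ on $H^1(A,\mathbf C)$. Let $\lambda$ be the sum of the coordinates along the $v_{3k}$; these vectors exist because $g\ge3$. We have
$$\mu_j([\sigma^ie_j])=\zeta^{-i}/q,\qquad\lambda([\sigma^ie_3])=\delta_{i0}-1/q.$$
So on $H^1(A,\mathbf Z)$, the form $\lambda$ takes integer values and $\mu_j$ takes values in $q^{-1}(1-\zeta)\mathbf Z[\zeta]$.

Consider the linear forms $\ell_j=\mu_j\wedge\lambda$ on $H^2(A,\mathbf C)$, for $j=1,2$. From (4.3 a) we get
$$\ell_1\Big(\sum i\,n_i\Big)\equiv\pm(q-1)\not\equiv0\pmod{1-\zeta}.\tag{4.3 b}$$
By the definition of $\nu$, we also have
$$\ell_2\circ(\varphi-1)=t\,\ell_1,\qquad\text{where }t=(\zeta^{q/p}-1)(\zeta^{-q/p}-1).$$

*c) The contradiction.* Put $n(m)=\sum_i\zeta^{mi}n_i$. This is the degree $2$ part of the restriction of $\operatorname{ch}_{\alpha^m}(s)$ to $P$.

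If $p$ divides $m$, then $\varphi$ fixes $n(m)$ by Proposition 3.2 *b)*, so $\ell_1(n(m))=0$. If $p$ does not divide $m$, Proposition 4.2 gives
$$t\,\ell_1(n(m))=\ell_2\big((\varphi-1)n(m)\big)\in q(1-\zeta)^3\,\mathbf Z[\zeta].$$
By Fourier inversion,
$$\ell_1\Big(\sum i\,n_i\Big)=\sum_{\substack{0<m<q\\ p\,\nmid\, m}}\frac{\ell_1(n(m))}{\zeta^{-m}-1}\ \in\ t^{-1}q(1-\zeta)^2\,\mathbf Z[\zeta].$$
Now $t$ divides $q(1-\zeta)$. Indeed, for odd $p$ it divides $p$. For $p=2$ we have $t=4$, and either $4$ divides $q$, or $q=1-\zeta=2$. Hence $\ell_1(\sum i\,n_i)$ is divisible by $1-\zeta$, which contradicts (4.3 b). ∎

## 5. Special curves

**(5.1)** In a family of abelian varieties defined over $\overline{\mathbf Q}$, some fibre over $\overline{\mathbf Q}$ has the generic Mumford–Tate group ([No], §1). Apply this to the Jacobians of the maximal abelian coverings of exponent $r$. We find that *for each $g\ge3$ and $r\geq2$, the theorem holds for some curve of genus $g$ defined over a number field.*

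**(5.2)** Assume $r\equiv2\pmod 4$, and take $p=q=2$. If an abelian variety $A_1$ has the full symplectic group as its Hodge group, and $\operatorname{Hom}(A_1,A_2)=0$, then $\operatorname{Hg}(A_1\times A_2)=\operatorname{Hg}(A_1)\times\operatorname{Hg}(A_2)$ ([M-Z], §3). So (H) holds as soon as the Prym variety of $\alpha$ has full symplectic Hodge group, and has no nonzero homomorphism to $JX$ or to the Prym variety of another double covering.

This is the case for a *very general hyperelliptic curve* of genus $g\ge3$. For an even set $S$ of its branch points, let $C_S$ be the double covering of $\mathbf P^1$ branched along $S$. The Prym varieties are isogenous to the products $JC_S\times JC_{S^c}$. Choose the basis in (1.4) so that $\alpha$ corresponds to a set $S_0$ of $2g$ points. Its Prym variety is then isogenous to $JC_{S_0}$.

Each nonzero $JC_S$ has full symplectic Hodge group, by monodromy [A], and is therefore simple. If $S\ne S_0$ also has $2g$ points, we can vary $JC_S$ while keeping $JC_{S_0}$ fixed, so the two are not isogenous. Thus $M^d_{\mathbf{PGL}_r}$ is not retract rational for these curves.

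**(5.3)** *For $g=2$, both components of $M_{\mathbf{PGL}_2}$ are rational.* We have $M_2^0=\mathbf P^3$ [N-R1]. Its quotient by $J_2$ is the Igusa quartic, which is dual to the Segre cubic and therefore rational [Do].

The space $M_2^1$ is an intersection of two diagonal quadrics in $\mathbf P^5$, on which $J_2$ acts by even changes of signs [Ne]. So the quotient is the double covering $y^2=X_1\cdots X_6$ of $\mathbf P^3$, where any four of the linear forms $X_i$ are independent. The functions $a=X_1/X_2$, $b=X_3/X_4$ and $c=X_5/X_6$ generate the function field of $\mathbf P^3$. The covering is obtained by adjoining $\sqrt{abc}$, so it is rational.

*Remark* 5.4. The proof of Theorem 1.9 applies unchanged to $M_r^d/\Gamma$ for any group $\Gamma$ with $J_q\subset\Gamma\subset J_r$. It therefore covers the group $\mathbf{SL}_r/\mu_s$ whenever some prime divides $s$ but not $r/s$. It says nothing about genus $2$ with $r\ge3$, about curves which fail (H), or about the spaces $M_r^d$ themselves.
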